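# Sharp stability for the anisotropic Faber–Krahn and Sobolev inequalities, and for the Gaussian Faber–Krahn inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quantitative Faber–Krahn inequality with the optimal exponent 2 for the $p$-Laplacian of an arbitrary norm, including crystalline and non-symmetric ones. The constant is explicit and does not depend on the norm. We also prove quadratic stability, in total variation, of the sharp Sobolev inequality for every norm and every $1<p<n$, and quadratic dimension-free stability of the Gaussian Faber–Krahn inequality. The proofs rest on a sharpened transfer of asymmetry between level sets, obtained by taking the maximum and the minimum of a function and its rearrangement.

## 1. Results

Let $1<p<\infty$ and $p'=p/(p-1)$. We work in two settings on $\mathbb R^n$.

* **(W)** Here $n\ge2$, $\mu$ is Lebesgue measure, $K$ is a bounded open convex set containing $0$, and $H(\xi)=\sup_{x\in K}x\cdot\xi$. The *model sets* are the Wulff shapes $x_0+rK$. We write $\|x\|_K=\inf\{r>0:x\in rK\}$.
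* **(G)** Here $n\geq1$, $\mu$ is the standard Gaussian measure, and $H(\xi)=|\xi|$. The *model sets* are the half-spaces.

Put
$$\mathcal E(u)=\int_{\mathbb R^n}H(-\nabla u)^p\,d\mu .$$
Given $1\le q<\infty$, call $u$ *admissible* if $0\le u\in W^{1,1}_{\rm loc}(\mathbb R^n)$, $\|u\|_{L^q(\mu)}=1$ and $\mathcal E(u)<\infty$. For a measurable set $\Omega$ with $0<\mu(\Omega)<\mu(\mathbb R^n)$, define
$$\lambda_{p,q}(\Omega)=\inf\{\mathcal E(u): u\text{ admissible},\ u=0\text{ a.e. outside }\Omega\},$$
$$A(\Omega)=\inf\Big\{\frac{\mu(\Omega\triangle B)}{\mu(\Omega)}: B\text{ a model set},\ \mu(B)=\mu(\Omega)\Big\}.$$
For open $\Omega$ and even $H$, the usual Dirichlet eigenvalue, defined through $C_c^\infty(\Omega)$, is at least $\lambda_{p,q}(\Omega)$, with equality on model sets. So our results apply to it as well.

Model sets minimize $\lambda_{p,q}$ at fixed measure; see [1, 3] for (W) and [10] for (G).

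**Theorem 1 (anisotropic Faber–Krahn).** *In setting (W), let $1/q>1/p-1/n$. There is an explicit $c=c(n,p,q)>0$, independent of $K$, such that whenever $0<|\Omega|=|rK|<\infty$,*
$$\lambda_{p,q}(\Omega)\ge\lambda_{p,q}(rK)\,\big(1+c\,A(\Omega)^2\big).$$
*For $p=q=2$ one can take $c=c_0n^{-19}$ with $c_0>0$ absolute.*

**Theorem 2 (Gaussian Faber–Krahn).** *In setting (G), let $q\le p$ and $0<V<1$. There is $c=c(V,p,q)>0$, independent of $n$, such that whenever $\mu(\Omega)=V$ and $B$ is a half-space of measure $V$,*
$$\lambda_{p,q}(\Omega)\ge\lambda_{p,q}(B)\,\big(1+c\,A(\Omega)^2\big).$$

Now take setting (W) with $p<n$ and $q=np/(n-p)$. The sharp Sobolev inequality [1, 9] says that $\mathcal E(u)\ge S$ for admissible $u$. Here $S$ is the common energy of the functions in
$$\mathcal M=\big\{v=c_1(1+c_2\|x-x_0\|_K^{p'})^{1-n/p}:\ c_1,c_2>0,\ x_0\in\mathbb R^n,\ \|v\|_q=1\big\}.$$

**Theorem 3 (anisotropic Sobolev).** *There is a computable $c=c(n,p)>0$, independent of $K$, such that every admissible $u$ satisfies*
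$$\mathcal E(u)\ge S\Big(1+c\inf_{v\in\mathcal M}\|u^q-v^q\|_{L^1}^2\Big).$$

In none of the three theorems can the exponent 2 be lowered (Section 6).

### Previous results

*Faber–Krahn.* For the Euclidean norm, the exponent 2 is due to Brasco, De Philippis and Velichkov [6] when $p=2$, and to Fusco and Zhang [15] for general $p$. Both proofs use a selection principle and free boundary regularity. Guerra, Machado and Ramos [17] recently obtained a computable constant for the Laplacian. Goldman, Novaga and Ruffini [16] adapted their argument to the fractional Laplacian.

For a general norm, the known level-set method gives the exponent 3; see the survey [5]. In Gauss space, Carbotti, Cito, La Manna and Pallara [7] proved the exponent 3 for $p=q=2$. To my knowledge, the exponent 2 was open in both cases.

*Sobolev.* Stability for the Euclidean norm is well understood [4, 8, 13, 20]. In particular, Figalli and Zhang [13] control the gradient distance with the optimal exponent $\max\{2,p\}$. For arbitrary $K$, Figalli, Maggi and Pratelli [12] proved sharp stability when $p=1$. For $1<p<n$ and arbitrary $K$, I know of no earlier estimate with any exponent.

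The distance in Theorem 3 dominates $\|u-v\|_q^q$. It is weaker than the gradient distance, about which we make no claim.

### Method

We start from the transfer of asymmetry of Hansen and Nadirashvili [18], as used by Brasco and De Philippis [5] and by Kim [19]. Let $a(s)$ be the unnormalized asymmetry of the superlevel set of measure $s$. Quantitative isoperimetry bounds an integral of $a^2$ by the deficit. The transfer lemma, which amounts to $|a'|\le1$, then bounds $A(\Omega)^3$. Test functions that are too flat near their zero level need separate treatment. This is Kim's "removal of $t_*$", and Step 2 of Section 4 is its counterpart.

The idea of reaching the exponent 2 by estimating $a'$ in terms of the deficit appears in [17]. There the estimate is proved for the Euclidean torsion function on bounded sets, using the strong isoperimetric inequality of Fusco and Julin [14], which controls normals.

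Our new ingredient is Lemma 4. It estimates $a'$ for every Sobolev function and needs no equation, no boundedness and no information on normals. It also controls the drift of the centres of the level sets, which is needed for Theorem 3.

## 2. Isoperimetric input

Let $M=\mu(\mathbb R^n)\in\{\infty,1\}$ and $\ell(s)=\min\{s,M-s\}$. Let $\Phi$ and $\varphi$ be the one-dimensional Gaussian distribution function and density. Define the *profile* $I$ and the *volume coordinates* $\sigma$ as follows.

* In (W), $I(s)=n|K|^{1/n}s^{1-1/n}$ and $\sigma(x)=|K|\,\|x-x_0\|_K^n$, with $x_0\in\mathbb R^n$.
* In (G), $I=\varphi\circ\Phi^{-1}$, $I(0)=I(1)=0$, and $\sigma(x)=\Phi(x\cdot\nu)$, with $|\nu|=1$.

Each $\sigma$ is locally Lipschitz, pushes $\mu$ forward to Lebesgue measure on $(0,M)$, and satisfies $H(\nabla\sigma)=I(\sigma)$ a.e. The model sets of measure $s$ are the sets $B_s^\sigma=\{\sigma<s\}$. For bounded, nonincreasing, absolutely continuous $g$,
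$$\mathcal E(g\circ\sigma)=\int_0^M(I|g'|)^p\,ds.\tag{1}$$

Let $P(E)=\int_{\partial^*E}H(\nu_E)\frac{d\mu}{dx}\,d\mathcal H^{n-1}$, where $\nu_E$ is the outer normal. Set $P(E)=\infty$ if $E$ does not have locally finite perimeter. For $\mu(E)=s\in(0,M)$ put
$$a(E)=\min_\sigma\mu(E\setminus B^\sigma_s)=\tfrac s2A(E)\le\ell(s).$$
The minimum is attained. In (G) the sphere is compact, and in (W) the function $x_0\mapsto|E\cap(x_0+rK)|$ is continuous and vanishes at infinity.

We use two published theorems.

* In (W), $P(E)\ge I(s)\big(1+A(E)^2/C(n)^2\big)$, where $C(n)=181n^7(2-2^{1-1/n})^{-3/2}$ (Figalli, Maggi and Pratelli [11]).
* In (G), $a(E)^2\le C\,(1+\Phi^{-1}(s)^2)\,(P(E)-I(s))$, where $C$ is absolute (Barchiesi, Brancolini and Julin [2]).

Thus in both settings
$$P(E)\ge I(s)\Big(1+\kappa(s)\frac{a(E)^2}{\ell(s)^2}\Big),\tag{2}$$
with $\kappa:(0,M)\to(0,1]$ continuous. In (W) we may take $\kappa=10^{-4}n^{-17}$. In (G), $\kappa$ does not depend on $n$.

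We also need the elementary bound
$$I(s+m)\,I(s-m)\ge I(s)^2\Big(1-\frac{6m^2}{\ell(s)^2}\Big),\qquad 0\le m\le\ell(s).\tag{3}$$
In (W), the left side equals $I(s)^2(1-m^2/s^2)^{1-1/n}$, so (3) is clear. In (G), put $x=\Phi^{-1}(s)$. The standard tail bound $\ell(s)\le\varphi(x)\min\{\sqrt{\pi/2},1/|x|\}$ gives
$$-(\log I)''(s)=\frac{1+x^2}{\varphi(x)^2}\le\frac3{\ell(s)^2}\le\frac3{s^2}+\frac3{(1-s)^2}.$$
Hence $I(s)/(s(1-s))^3$ is log-convex. The left side of (3) is therefore at least $I(s)^2(1-m^2/\ell(s)^2)^6$, and (3) follows.

## 3. Sharp transfer of asymmetry

Let $E\subset E'$ have measures $s\le s'$. Comparing first their unions and then their intersections with $B_s^\sigma\subset B_{s'}^\sigma$ gives
$$\big|\mu(E'\setminus B^\sigma_{s'})-\mu(E\setminus B^\sigma_s)\big|\le s'-s,\qquad\text{and hence}\qquad|a(E')-a(E)|\le s'-s.\tag{4}$$
This is the classical transfer of asymmetry.

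Let $u$ be admissible, and let $f:(0,M)\to[0,\infty)$ be its nonincreasing rearrangement with respect to $\mu$. Choose increasing sets $(E_s)_{0<s<M}$ with
$$\mu(E_s)=s,\qquad\{u>f(s)\}\subset E_s\subset\{u\ge f(s)\}.$$
Such sets exist because $\mu$ has no atoms: each level set of positive measure can be filled gradually. If $u$ vanishes outside $\Omega$, we fill $\Omega\cap\{u=0\}$ before the rest of $\{u=0\}$, so that $E_{\mu(\Omega)}=\Omega$. Put
$$m_\sigma(s)=\mu(E_s\setminus B_s^\sigma),\qquad a(s)=a(E_s)=\min_\sigma m_\sigma(s).$$
By (4), these functions are 1-Lipschitz.

**Lemma 4.** *The function $f$ is locally absolutely continuous. Put $w=(I|f'|)^p$. There is a measurable $\beta:(0,M)\to[0,1]$ such that:*

* **(a)** $\displaystyle\int_0^Mw\,(1+\beta^2)\,ds\le\mathcal E(u)$;
* **(b)** $a\le\kappa^{-1/2}\,\ell\,\beta$ *a.e.;*
* **(c)** *for every $\sigma$,* $\ |m_\sigma'|^2\le p'\,(\beta^2+6m_\sigma^2/\ell^2)$ *a.e.;*
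* **(d)** $a'\le(7p'/\kappa)^{1/2}\beta$ *a.e.*

*Proof.* Suppose that $g\in W^{1,1}_{\rm loc}$ takes values in $[t',t]$, equals $t$ on a set $C$, and equals $t'$ outside a set $C'\supset C$ of finite measure. The coarea formula gives $\int_{t'}^tP(\{g>\tau\})\,d\tau=\int_{C'\setminus C}H(-\nabla g)\,d\mu$. By Hölder's inequality,
$$\Big((t-t')\inf_{C\subset E\subset C'}P(E)\Big)^p\le\mathcal E(g)\,\mu(C'\setminus C)^{p-1}.\tag{5}$$

Let $J(s)=\int_{E_s}H(-\nabla u)^p\,d\mu$. For $0<s<s+h<M$, put $t=f(s)$, $t'=f(s+h)$, and write $\hat g=\min\{t,\max\{t',g\}\}$ for the truncation of a function $g$.

*Step 1: the function $u$.* We have $\hat u=t$ on $E_s$, $\hat u=t'$ outside $E_{s+h}$, and $\mathcal E(\hat u)\le J(s+h)-J(s)$. So (5) gives
$$\big(f(s)-f(s+h)\big)\inf_{E_s\subset E\subset E_{s+h}}P(E)\le\big(J(s+h)-J(s)\big)^{1/p}h^{1/p'}.\tag{6}$$
The infimum is at least $\min_{[s,s+h]}I$. Summing (6) over disjoint intervals and using Hölder's inequality shows that $f$ is locally absolutely continuous.

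Now let $f$ and $J$ be differentiable at $s$. Divide (6) by $h$, let $h\downarrow0$, and use (2) and (4). This gives
$$J'\ge w\,(1+\kappa a^2/\ell^2)^p\quad\text{a.e.}\tag{7}$$
Define $\beta^2=\min\{1,J'/w-1\}$ where $w>0$, and $\beta=1$ elsewhere. Since $\int J'\le\mathcal E(u)$, (a) holds.

Where $\beta=1$, statements (b)–(d) follow from $a\le\ell$ and (4). Where $\beta<1$, (b) follows from (7). It remains to prove (c) and (d) where $\beta<1$.

*Step 2: the maximum and the minimum.* Fix $s$ with $\beta(s)<1$ at which $f$ and $J$ are differentiable and which is a Lebesgue point of $w$. These conditions do not involve $\sigma$. We have $w(s)>0$ and $J'(s)=w(s)(1+\beta(s)^2)$.

Fix any $\sigma$, write $m=m_\sigma$, and set
$$v=f\circ\sigma,\qquad g_+=\max\{\hat u,\hat v\},\qquad g_-=\min\{\hat u,\hat v\}.$$
At almost every point, $(\nabla g_+,\nabla g_-)$ is a permutation of $(\nabla\hat u,\nabla\hat v)$. Hence, by (1),
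$$\mathcal E(g_+)+\mathcal E(g_-)=\mathcal E(\hat u)+\mathcal E(\hat v)\le J(s+h)-J(s)+\int_s^{s+h}w.\tag{8}$$

The sets $C_s^+=E_s\cup B_s^\sigma$ and $C_s^-=E_s\cap B_s^\sigma$ increase with $s$ and have measures $s\pm m(s)$. Moreover $g_\pm=t$ on $C_s^\pm$ and $g_\pm=t'$ outside $C^\pm_{s+h}$. With $d_h=(m(s+h)-m(s))/h\in[-1,1]$, we have
$$\mu(C^\pm_{s+h}\setminus C^\pm_s)=h(1\pm d_h).$$
So (5) and the isoperimetric inequality $P(E)\ge I(\mu(E))$ give, as $h\downarrow0$,
$$\Big(\frac{t-t'}h\Big)^p\big(I(s\pm m(s))+o(1)\big)^p\le\frac{\mathcal E(g_\pm)}h\,(1\pm d_h)^{p-1}.$$

Multiply these two inequalities. Bound $\mathcal E(g_+)\mathcal E(g_-)$ by the square of the arithmetic mean and use (8). Every limit point $d$ of $d_h$ then satisfies
$$w^2\,\Theta^p\le\Big(\frac{J'+w}2\Big)^2(1-d^2)^{p-1},\qquad\Theta=\frac{I(s+m)I(s-m)}{I(s)^2},$$
with all functions evaluated at $s$. By (3) and Bernoulli's inequality,
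$$1-d^2\ge\Big(1-\frac{6m^2}{\ell^2}\Big)_+^{p'}\Big(1+\frac{\beta^2}2\Big)^{-2/(p-1)}\ge1-\frac{6p'm^2}{\ell^2}-\frac{\beta^2}{p-1}.$$
Thus
$$d^2\le p'(\beta^2+6m^2/\ell^2),\tag{9}$$
which proves (c).

For (d), suppose also that $a'(s)$ exists, and choose $\sigma$ with $m_\sigma(s)=a(s)$. Then $a(s+h)-a(s)\le hd_h$, so $a'(s)\le d$. By (9) and (b), $d^2\le p'(1+6/\kappa)\beta^2\le7p'\beta^2/\kappa$. ∎

## 4. Proof of Theorems 1 and 2

Let $V=\mu(\Omega)$. In (W), both statements of Theorem 1 are invariant under dilations of $K$ and of $\Omega$. So we assume there that $|K|=n^{-n}$ and $V=1$, which gives $I(s)=s^{1-1/n}$.

For $0<U<M$, let $\Lambda(U)$ be the infimum of $\int_0^U(I|g'|)^p/\|g\|_q^p$ over nonzero, nonincreasing, locally absolutely continuous $g\in L^q$ on $(0,U]$ with $g(U)=0$. By Lemma 4(a), (1) and truncation, $\Lambda(U)=\lambda_{p,q}(B_U^\sigma)$. Write $\Lambda=\Lambda(V)$.

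We claim that $\Lambda>0$ and that there is $V_0\in(0,V/2]$ with
$$\varepsilon:=1-\big(\Lambda/\Lambda(V_0)\big)^{1/p}>0.$$

* In (W), Hölder's inequality gives $g(s)\le\|Ig'\|_p\,\|1/I\|_{L^{p'}(s,1)}$. The last factor lies in $L^q(0,1)$ because $1/q>1/p-1/n$. This gives an explicit positive lower bound for $\Lambda$. By scaling, $\Lambda(U)=\Lambda\,U^{1-p/n-p/q}$. So $V_0=1/2$ works, with $\varepsilon=1-2^{1/p-1/n-1/q}$.
* In (G), Hardy's inequality gives $\|g\|_q\le\|g\|_p\le p\|sg'\|_p$. Since $I(s)/s$ is decreasing, $\Lambda(U)\ge(I(U)/(pU))^p$. This bound is positive and tends to infinity as $U\to0$.

Let $I_{\max}$ and $I_{\min}$ be the extrema of $I$ on $[V/2,V]$, and let $\kappa_0$ be the minimum of $\kappa$ there. Define positive numbers $b,\eta,N$ by
$$b=V_0\Big(\frac{\varepsilon}{2V^{1/q}}\Big)^{q-1},\qquad(2\eta I_{\max})^p=\frac{\Lambda b\eta}2,\qquad N=\frac2{b\eta}\Big(1+\Big(\frac{2I_{\max}}{I_{\min}}\Big)^p\Big).$$
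The equation for $\eta$ has a solution because $p>1$. These constants depend only on $(n,p,q)$ in (W), and only on $(V,p,q)$ in (G).

Let $u$ be admissible and vanish outside $\Omega$, and write $\mathcal E(u)=\Lambda(1+\delta)$. Both theorems follow once we show
$$\delta\ge cA(\Omega)^2,\qquad c=\min\Big\{\frac\varepsilon8,\ \frac{\kappa_0V}{50p'N}\Big\}.\tag{10}$$
Since $A(\Omega)\le2$, we may assume $\delta\le\varepsilon/2$. Use the notation of Section 3, with $E_V=\Omega$ and $f(V)=0$. We have $\int w\ge\Lambda$, so Lemma 4(a) gives
$$\int w\le\Lambda(1+\delta),\qquad\int w\beta^2\le\Lambda\delta.\tag{11}$$

*Step 1: $f$ is not concentrated near $s=0$.* By the definition of $\Lambda(V_0)$,
$$\|(f-f(V_0))_+\|_q\le(1+\delta)^{1/p}(1-\varepsilon)\le1-\varepsilon/2.$$
Since $\|f\|_q=1$, the triangle inequality gives $f(V_0)V^{1/q}\ge\varepsilon/2$. Hence $\int_0^{V_0}f^{q-1}\ge b$.

*Step 2: $f$ is rarely flat.* Let $Z=\{s\in(V/2,V):|f'(s)|\le\eta\}$, and consider the competitor
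$$g(s)=f(s)+\eta\,|Z\cap(s,V)|.$$
Hölder's inequality and Step 1 give $\|g\|_q\ge\int_0^V f^{q-1}g\ge1+b\eta|Z|$. Also $|g'|\le2\eta$ a.e. on $Z$, and $g'=f'$ a.e. off $Z$. Therefore
$$\Lambda(1+b\eta|Z|)\le\Lambda\|g\|_q^p\le\int(I|g'|)^p\le\Lambda(1+\delta)+\tfrac12\Lambda b\eta|Z|.$$
Thus $|Z|\le2\delta/(b\eta)$.

On $(V/2,V)\setminus Z$ we have $w\ge(\eta I_{\min})^p$. By (11) and $\beta\le1$,
$$\int_{V/2}^V\beta^2\le|Z|+\frac{\Lambda\delta}{(\eta I_{\min})^p}\le N\delta.\tag{12}$$

*Step 3: transfer to $\Omega$.* Average the identity $a(V)=a(s)+\int_s^Va'$ over $s\in(V/2,V)$. Lemma 4(b), Lemma 4(d), the bound $\ell\le V$ and (12) give
$$a(V)\le\frac{2+\sqrt{7p'}}{\sqrt{\kappa_0}}\int_{V/2}^V\beta\le5\Big(\frac{p'VN\delta}{2\kappa_0}\Big)^{1/2}.$$
Since $A(\Omega)=2a(V)/V$, this proves (10).

Finally, take $p=q=2$ in (W). Then $\varepsilon\ge1/(2n)$ and $b=\varepsilon/4$. Since $I(s)\ge s$ on $(0,1)$, Hardy's inequality gives $\Lambda\ge1/4$, so $\eta=\Lambda b/8\ge b/32$. Also $I_{\max}/I_{\min}\le2$. Hence $N\le Cn^2$ with $C$ absolute, and $c\ge c_0n^{-19}$. ∎

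## 5. Proof of Theorem 3

Again assume $|K|=n^{-n}$, so that $I(s)=s^{1-1/n}$ and $\ell(s)=s$. In this section $c$ and $C$ denote positive constants depending only on $n$ and $p$. None of them comes from a compactness argument.

Put $\alpha=p'/n$ and $F(s)=c(1+s^\alpha)^{-n/q}$, normalized so that $d\pi=F^q\,ds$ is a probability measure on $(0,\infty)$. Then $F\circ\sigma\in\mathcal M$ for every $\sigma$. A direct computation gives
$$X_0:=I|F'|F^{-q/p}=c\,s^{\alpha/p},\qquad X_0^{p-1}=c\,s^{1/n},\qquad\int X_0^p\,d\pi=S.$$

We often regard functions of $s$ as functions of $y=\log s$, and a dot denotes $d/dy$. In this variable $d\pi=\rho\,dy$, where $\rho=sF^q$. The function $\log\rho$ is Lipschitz, and
$$\rho(y)\asymp e^{y}\quad(y\le0),\qquad\rho(y)\asymp e^{-y/(p-1)}\quad(y\ge0).\tag{13}$$

Let $u$ be admissible, write $\mathcal E(u)=S(1+\delta)$, and use the notation of Section 3.

### Step 1: the one-dimensional deficit

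This step is the mass transport argument of [9], used in one dimension as in [8].

The function $f$ is continuous. It is positive exactly on $(0,L)$, where $L=|\{u>0\}|\le\infty$, and it tends to $0$ at $L$. Define a $C^1$ diffeomorphism $T:(0,\infty)\to(0,L)$ by $\int_0^{T(s)}f^q=\int_0^sF^q$. Then $f(T)^qT'=F^q$.

The dilations $u\mapsto k^{n/q}u(k\,\cdot)$ preserve the statement of the theorem, so we may assume $T(1)=1$. Put
$$X=(w/f^q)^{1/p}\circ T,\qquad\zeta=\frac{sT'}T,\qquad\psi=\log\frac Ts,\qquad\xi=\min\{1,|\zeta-1|\}.$$
Note that $\int X^p\,d\pi=\int w$ and $\dot\psi=\zeta-1$.

Let $r=q(1-1/n)=1+q/p'$. Then $XF^q=-\frac1rT^{1-1/n}\,(f(T)^r)'$ and $f(T)^r=F^r(T')^{1/n-1}$. The function $T^{1-1/n}s^{1/n}$ increases from $0$, and $f(T)^r$ decreases to $0$. So Tonelli's theorem justifies the integration by parts
$$\int Xs^{1/n}\,d\pi=\frac1r\int f(T)^r\,\big(T^{1-1/n}s^{1/n}\big)'\,ds=\frac1r\int F^r\,\big(1+\Psi(\zeta)\big)\,ds,$$
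where
$$\Psi(\zeta)=\Big(1-\frac1n\Big)\zeta^{1/n}+\frac1n\zeta^{1/n-1}-1.$$
Since $\Psi(1)=0$ and $\Psi'(\zeta)=\frac{n-1}{n^2}\zeta^{1/n-2}(\zeta-1)$, we have $\Psi(\zeta)\ge c\,\xi^2$. The same computation with $f=F$ gives $\int X_0s^{1/n}\,d\pi=\frac1r\int F^r\,ds$.

Let $Q=X^p-X_0^p-pX_0^{p-1}(X-X_0)$, which is nonnegative by convexity. Subtracting the two identities yields
$$\int w-S=\int Q\,d\pi+c\int\Psi(\zeta)F^r\,ds.$$
Since $F$ is bounded and $r<q$, we have $F^r\ge cF^q$. Together with Lemma 4(a), this gives
$$\int w\beta^2\,ds+\int Q\,d\pi+\int\xi^2\,d\pi\le C\delta.\tag{14}$$

### Step 2: the profiles are close

We claim that
$$\int\min\{1,|\psi|\}\,d\pi+\|f^q-F^q\|_{L^1(0,\infty)}\le C\sqrt\delta.\tag{15}$$

Put $R=Tf(T)^q=\rho/\zeta$. Since $f$ is nonincreasing, for $y<y_1$ we have
$$R(y_1)-R(y)\le\big(T(y_1)-T(y)\big)f(T(y_1))^q\le\int_y^{y_1}\rho.\tag{16}$$
Fix $\varepsilon_0=\varepsilon_0(n,p)\in(0,1/16]$ such that $\rho$ changes by a factor of at most 2 on any interval of length $\varepsilon_0$. For $k\in\mathbb Z$, let $\xi_k=\int_k^{k+2}\xi\,dy$.

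Suppose $\xi_k<\varepsilon_0$. Then for each $y\in[k,k+1]$ there is $y_1\in(y,y+\varepsilon_0)$ with $\xi(y_1)<1$, and hence $\zeta(y_1)<2$. By (16),
$$R(y)\ge\tfrac14\rho(y)-2\varepsilon_0\rho(y)\ge\tfrac18\rho(y).$$
Thus $\zeta\le8$ and $|\dot\psi|\le7\xi$ on $[k,k+1]$. Consequently, whether or not $\xi_k<\varepsilon_0$,
$$\min\{1,\operatorname{osc}_{[k,k+1]}\psi\}\le C\xi_k.$$

Now $\psi=0$ at $y=0$. So on $[j,j+1]$ we have $\min\{1,|\psi|\}\le C\sum_k\xi_k$, where $k$ runs over the integers between $0$ and $j$ inclusive. Multiply by $\rho(j)$, sum over $j$, and exchange the sums. The geometric decay (13) and (14) give
$$\int\min\{1,|\psi|\}\,d\pi\le C\sum_{k\in\mathbb Z}\rho(k)\xi_k\le C\int\xi\,d\pi\le C\sqrt\delta.$$

Next, $F(T)^q/f(T)^q=\zeta\,\rho(y+\psi)/\rho(y)\ge\zeta e^{-C|\psi|}$. Both $f^q$ and $F^q$ have integral 1, so
$$\|f^q-F^q\|_1=2\int\Big(1-\frac{F(T)^q}{f(T)^q}\Big)_+d\pi\le C\int\big(\xi+\min\{1,|\psi|\}\big)\,d\pi\le C\sqrt\delta.$$
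This proves (15).

### Step 3: a bound for $\beta$ with a fixed weight

Let $\omega(y)=\min\{1,e^{\alpha y}\}\rho(y)$. We claim that
$$\int\beta\,\omega\,dy=\int\beta\min\{1,s^\alpha\}F^q\,ds\le C\sqrt\delta.\tag{17}$$
By (15), we may replace $F^q$ by $f^q$. After a change of variables, it remains to bound $\int\beta(T)\min\{1,T^\alpha\}\,d\pi$. Again by (15), the set $\{|\psi|>1\}$ contributes at most $C\sqrt\delta$.

Note that $X_0^p\le C(X^p+Q)$, because $Q\ge cX_0^p$ when $X\le X_0/2$. So on $\{|\psi|\le1\}$,
$$\min\{1,T^\alpha\}\le T^{\alpha/2}\le CX_0^{p/2}\le C(X^p+Q)^{1/2}.$$
By the Cauchy–Schwarz inequality, $\beta\le1$ and (14), this set contributes at most
$$C\Big(\int\beta(T)^2X^p\,d\pi+\int Q\,d\pi\Big)^{1/2}=C\Big(\int w\beta^2\,ds+\int Q\,d\pi\Big)^{1/2}\le C\sqrt\delta.$$
This proves (17).

### Step 4: one centre serves all levels

Let $B_s(x)$ be the Wulff shape of measure $s=e^y$ centred at $x$. Put
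$$\theta_x(y)=\frac{|E_s\triangle B_s(x)|}{2s},\qquad D_y(x,x')=\frac{|B_s(x)\triangle B_s(x')|}{2s},\qquad\beta_k=\int_k^{k+1}\beta\,dy.$$
If $\sigma$ is centred at $x$, then $\theta_x=m_\sigma/s$ and $\dot\theta_x=m_\sigma'-\theta_x$. So Lemma 4(b) and (c) give
$$\min_x\theta_x\le C\beta,\qquad|\dot\theta_x|\le C(\beta+\theta_x)\qquad\text{a.e.}$$

Choose a point of $[k,k+1]$ at which the first inequality holds and $\beta\le\beta_k$. Let $x_k$ be an optimal centre at that point. Grönwall's inequality gives $\theta_{x_k}\le C\beta_k$ on all of $[k,k+1]$. By the triangle inequality at $y=k$,
$$D_k(x_{k-1},x_k)\le C(\beta_{k-1}+\beta_k).$$

For a unit vector $\nu$ and $t\geq0$, Fubini's theorem gives
$$|K\setminus(K+t\nu)|=\int_{\nu^\perp}\min\{t,\mathcal H^1(K\cap(z+\mathbb R\nu))\}\,dz.$$
This function of $t$ is nondecreasing and concave, and vanishes at $0$. By scaling, it follows that
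$$D_y\le\max\{1,e^{(k-y)/n}\}\,D_k.$$
Now chain the centres from $x_0$ to $x_j$. For $y\in[j,j+1]$ we obtain
$$\theta_{x_0}(y)\le C\sum_{k=0}^j\beta_k\quad(j\ge0),\qquad\theta_{x_0}(y)\le C\sum_{k=j}^0e^{(k-j)/n}\beta_k\quad(j<0).$$

By (13), $\omega(y)\asymp e^{-y/(p-1)}$ for $y\ge0$ and $\omega(y)\asymp e^{(1+\alpha)y}$ for $y\le0$. Multiply by $\omega(j)$, sum over $j$, and exchange the sums. The resulting geometric series converge because $1+\alpha>1/n$. By (17),
$$\int\theta_{x_0}\,\omega\,dy\le C\sum_{k\in\mathbb Z}\omega(k)\beta_k\le C\int\beta\,\omega\,dy\le C\sqrt\delta.\tag{18}$$

### Step 5: conclusion

Let $\sigma$ be centred at $x_0$, and put $v=F\circ\sigma\in\mathcal M$. Define $\sigma_u(x)=\inf\{s:x\in E_s\}\in[0,\infty]$, and set $f(\infty)=F(\infty)=0$.

Since $f$ is continuous, $u=f\circ\sigma_u$ a.e. Also, $\sigma_u$ pushes Lebesgue measure on $\{\sigma_u<\infty\}$ forward to Lebesgue measure on $(0,\infty)$. So (15) gives
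$$\|u^q-F(\sigma_u)^q\|_1=\|f^q-F^q\|_1\le C\sqrt\delta.$$
Finally, $s|(F^q)'|\le p'\min\{1,s^\alpha\}F^q$. The layer cake formula and (18) give
$$\|F(\sigma_u)^q-v^q\|_1=\int_0^\infty|E_s\triangle B_s(x_0)|\,|(F^q)'|\,ds\le2p'\int\theta_{x_0}\,\omega\,dy\le C\sqrt\delta.$$
Hence $\|u^q-v^q\|_1\le C\sqrt\delta$. ∎

## 6. The exponent 2 is optimal

Let $n\ge2$, and take either (G), or (W) with $K$ the Euclidean ball. Fix a model set $B=B_V^\sigma$ and a small ball $U$ centred on $\partial B$. Take $\chi\in C_c^\infty(U)$ such that the vector field
$$Y=(d\mu/dx)^{-1}(\partial_2\chi,-\partial_1\chi,0,\dots,0)$$
is not everywhere tangent to $\partial B$. This is possible after a rotation of coordinates. The flow $G_t$ of $Y$ preserves $\mu$ and is the identity outside $U$.

*The deficits are $O(t^2)$.* Let $v=g\circ\sigma$ be admissible with $g$ nonincreasing, and put $v_t=v\circ G_t^{-1}$. The function
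$$t\mapsto\mathcal E(v_t)=\int|(DG_t)^{-\top}\nabla v|^p\,d\mu$$
has second derivative bounded by $C\mathcal E(v)$ for $|t|\le1$, with $C$ independent of $v$. By Lemma 4(a), it is minimal at $t=0$. Hence $\mathcal E(v_t)\le(1+Ct^2)\mathcal E(v)$. So the sets $\Omega_t=G_t(B)$ have Faber–Krahn deficit $O(t^2)$. If $v\in\mathcal M$, the functions $v_t$ have Sobolev deficit $O(t^2)$.

*The distances are at least $c|t|$.* For small $t$ we have $\mu(\Omega_t\triangle B)\ge c|t|$. The model sets of measure $V$ form a smooth finite-dimensional family, and no nonzero first-order variation of $B$ in this family vanishes outside $U$. Since $\Omega_t=B$ outside $U$, every such model set $B'$ close to $B$ satisfies
$$\mu(\Omega_t\triangle B')\ge\mu\big((B\triangle B')\setminus U\big)\ge c\,\mu(B\triangle B').$$
The triangle inequality then gives $\mu(\Omega_t\triangle B')\ge c|t|$. Model sets that are not close to $B$ stay a fixed distance from $\Omega_t$. Hence $A(\Omega_t)\ge c|t|$.

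The same argument applies to the finite-dimensional family $\mathcal M$, starting from $\|v_t^q-v^q\|_1\ge c|t|$. It gives $\inf_{v'\in\mathcal M}\|v_t^q-(v')^q\|_1\ge c|t|$. So Theorems 1–3 fail with any exponent smaller than 2.
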